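\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sto}{Sto}
\DeclareMathOperator{\Com}{Com}

\begin{document}
\title{Integral points on wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

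\begin{abstract}
We prove that integral points over an explicit number field are Zariski dense
in every wild character variety for $\GL_n$ whose formal monodromy eigenvalues
are algebraic units. The genus, the irregular classes and the conjugacy classes
are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Meromorphic connections and Stokes data}\label{ss:stokes}
Let $\Sigma$ be a compact connected Riemann surface of genus $g$ and let
$D\subset\Sigma$ be a finite set. At each $p\in D$, with local coordinate $z$,
we fix an \emph{irregular class} of rank $n$. This is a finite family
$(q_i)_{i\in E}$ of distinct polynomials without constant term in a root of
$z^{-1}$, together with multiplicities $n_i\geq1$ of sum $n$. Continuation once
around $p$ is required to send $q_i$ to $q_{\sigma(i)}$, for a permutation
$\sigma$ preserving the multiplicities. We decompose $\C^n=\bigoplus V_i$ into
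coordinate subspaces of dimensions $n_i$, and we set
\[
H=\prod_i\GL(V_i),\qquad
H^\sigma=\{h\in\GL_n\mid hV_i=V_{\sigma(i)}\text{ for all }i\}.
\]
For $d\in\mathbb R$, the \emph{Stokes group} is
$\Sto_d=1+\bigoplus\Hom(V_j,V_i)$, the sum running over the pairs $i\neq j$
for which the leading term of $q_i-q_j$ is real and negative on $\arg z=d$. The
direction $d$ is \emph{singular} if $\Sto_d\neq1$. We choose $z$ so that $0$ is
not singular, and we denote by $d_1<\dots<d_s$ the singular directions in
$(0,2\pi)$. An index $p$ is added to these objects when needed.

Let $\Rep$ be the affine scheme of the tuples of matrices $A_j,B_j,C_p\in\GL_n$,
$h_p\in H_p^\sigma$ and $S_{p,\nu}\in\Sto_{p,d_\nu}$ satisfying
\begin{equation}\label{eq:rep}
\prod_{j=1}^g[A_j,B_j]\ \prod_{p\in D}C_p^{-1}h_pS_{p,s_p}\cdots S_{p,1}C_p=1,
\end{equation}
where $[A,B]=ABA^{-1}B^{-1}$. By the Riemann--Hilbert correspondence, the orbits
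of $\GL_n\times\prod H_p$ in $\Rep(\C)$ classify the meromorphic connections on
$(\Sigma,D)$ with the given irregular classes (see \cite{Bo14,BY,Bo21}).

For each orbit $\omega$ of $\sigma$, at each point of $D$, let us also fix a
conjugacy class $\cC_\omega\subset\GL_{n_i}(\C)$, where $i\in\omega$. We denote
by $\Rep(\cC)$ (resp.\ $\Rep(\overline\cC)$) the subset of $\Rep(\C)$ on which
each formal monodromy $h^{|\omega|}|_{V_i}$ lies in $\cC_\omega$ (resp.\ in its
closure). The affine quotient of $\Rep(\overline\cC)$ is the \emph{wild
character variety}. When all the $q_i$ vanish, it is a usual (tame) character
variety.

\subsection{Stokes data and integrality}
The scheme $\Rep$ is defined over $\Z$. Its points in a subring $R\subset\C$ are
the tuples whose matrices all belong to $\GL_n(R)$. For tame character
varieties, Litt \cite{Litt} asked whether the integral points over some number
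field are Zariski dense, and Coccia and Litt \cite{CL} conjectured that they
are. We treat the irregular form of this problem, which has two parts:
\begin{itemize}
\item to decide for which classes $\cC$ there is a number field $K$ such that
the $\mathcal O_K$-points are Zariski dense in $\Rep(\cC)$;
\item to produce such a field.
\end{itemize}

\subsection{Statement of the results}

\begin{assumption}\label{ass}
Throughout, $R$ is a subring of $\C$ such that
\begin{enumerate}
\item[(a)] the group $R^\times$ is infinite;
\item[(b)] there are $t_1,\dots,t_n\in R^\times$ with $t_i-t_j\in R^\times$ for
$i\neq j$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
If the eigenvalues of all the classes $\cC_\omega$ belong to $R^\times$, then
$\Rep(R)\cap\Rep(\cC)$ is Zariski dense in $\Rep(\cC)$. The same holds with
$\overline\cC$ in place of $\cC$.
\end{theorem}

The images of these points are then dense in every irreducible component of the
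wild character variety. No genericity, semisimplicity or irreducibility is
assumed, and the irregular classes may be ramified.

\begin{corollary}\label{cor:main}
If $\Rep(\cC)$ is not empty, the following are equivalent:
\begin{enumerate}
\item the eigenvalues of the classes $\cC_\omega$ are algebraic units;
\item $\Rep(\cC)$ contains a point over the ring of all algebraic integers;
\item for some number field $K$, the $\mathcal O_K$-points are Zariski dense in
$\Rep(\cC)$.
\end{enumerate}
One can take for $K$ the field generated by the eigenvalues and by a primitive
$\ell$-th root of unity $\zeta$, for any prime $\ell>\max(n,3)$.
\end{corollary}

\begin{proof}
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear. Assume (1), and
let $K$ be as stated. The cyclotomic units $t_i=1+\zeta+\dots+\zeta^{i-1}$
satisfy $t_i-t_j=\zeta^jt_{i-j}$ for $i>j$, and $\mathcal O_K^\times$ is
infinite since $\ell\geq5$. So Theorem \ref{thm:main} applies to
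$R=\mathcal O_K$.
\end{proof}

\begin{remarks}\mbox{}
\begin{enumerate}
\item Potential density for tame $\SL_2$-character varieties was proved in
\cite{CL}. The closest earlier result is \cite{OA}, which treats every
component of the tame $\SL_n$-character varieties of curves with
quasi-unipotent boundary monodromy, integrality being measured in the character
variety. We do not use that result, and we have not compared its proof with
ours. Theorem \ref{thm:main} covers all irregular classes. It also gives
integral matrices, over a field that is independent of $g$ and of the
exponents $q_i$.
\item On the irregular side, integral structures on rigid connections on
$\mathbb P^1$ are discussed in \cite{Sa}, and integral unipotent Stokes matrices
of rank four in \cite{FW}. Since irreducibility is an open condition,
Corollary~\ref{cor:main} gives an existence statement without rigidity: if
formal data with unit eigenvalues are realized by an irreducible connection,
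they are realized by one whose Stokes and connection matrices are integral.
\item The idea of following the position of a flag along a product of matrices
goes back to Deodhar \cite{De}. Mellit \cite{Me} used it to decompose tame
character varieties having a regular semisimple class into products of tori
and affine spaces. We follow a single subspace instead, and keep matrix
unknowns of smaller size, so that no regular class is needed. The use of Dehn
twists in \S\ref{sec:closed} is in the spirit of \cite{CL}.
\item Condition (a) cannot be dropped, as the case $n=g=1$ shows. Condition (b)
is used only in \S\ref{sec:closed}, and we do not know whether it is necessary.
The Jordan types are prescribed over $\C$, and they may degenerate modulo a
prime of $R$. Groups other than $\GL_n$ are not treated.
\end{enumerate}
\end{remarks}

\subsection{Quadratic systems}\label{ss:systems}
We prove the theorem by induction on the rank, within a larger class of matrix
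equations which we now define.

Rows and columns of a submatrix are always read in increasing order. Thus a
matrix indexed by two sets of $r$ integers is an $r\times r$ matrix. Let
$\bI=(I_1,\dots,I_e)$ be an ordered partition of a finite set of integers. Empty
parts are ignored. We denote by $P_\bI$ the group of invertible matrices $X$
with $X_{I_a,I_b}=0$ for $a>b$, and by $N_\bI$ the subgroup on which moreover
$X_{I_a,I_a}=1$ for all $a$. The ordered partitions induced on a subset $S$ and
on its complement are written $\bI\cap S$ and $\bI\smallsetminus S$.

\begin{definition}
A \emph{variable} $\xi$ of size $r$ is a symbol standing for an element of
$\GL_r$. A \emph{letter} of rank $r$ consists of
\begin{itemize}
\item a row partition $\bI$ and a column partition $\bJ$ of $\{1,\dots,r\}$,
both ordered, with $|I_a|=|J_a|$ for all $a$;
\item for each $a$, a \emph{label} of the form $\lambda$, $\lambda\xi$ or
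$\lambda\xi^{-1}$, where $\lambda\in R^\times$ and $\xi$ is a variable of size
$|I_a|$.
\end{itemize}
Once matrices are assigned to the variables, a \emph{value} of the letter is any
matrix $X$ such that $X_{I_a,J_b}=0$ for $a>b$ and $X_{I_a,J_a}$ is the $a$-th
label. The blocks with $a<b$ are arbitrary. The letter is \emph{proper} if $\bI$
has at least two parts.
\end{definition}

The set of values is stable under $N_\bI$ on the left and under $N_\bJ$ on the
right. The inverses of the values of a letter $X$ are the values of a letter
$X^{-1}$, obtained by exchanging the two partitions and inverting the labels.
We write $[\bI]$ for the letter whose set of values is $N_\bI$.

\begin{definition}
A \emph{word} of rank $r$ is a finite sequence of letters of rank $r$, taken up
to cyclic permutation. A \emph{quadratic system} $\cS$ is a finite family of
words, of possibly different ranks, in which each variable occurs exactly twice,
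once as $\xi$ and once as $\xi^{-1}$. A \emph{solution} assigns an invertible
matrix to each variable and a value to each occurrence of a letter, so that the
product along each word is the identity. The solutions form an affine
$R$-scheme $\Sol(\cS)$.
\end{definition}

We call an $R$-scheme $Y$ \emph{dense} if $Y(R)$ is Zariski dense in $Y(\C)$.

\begin{theorem}\label{thm:systems}
If the words of a quadratic system $\cS$ have rank at most $n$, then
$\Sol(\cS)$ is dense.
\end{theorem}

Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from Theorem
\ref{thm:systems}. The main construction is in Section \ref{sec:split}, where a
word containing a proper letter is split along a subspace. Sections
\ref{sec:open} and \ref{sec:closed} carry out the induction, and the latter ends
with an application to multiplicative quiver varieties.

\section{Stokes data and quadratic systems}\label{sec:reduction}

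\subsection{Reminder on density}
We say that $Y$ is \emph{covered} by a family of $R$-schemes if there are
$R$-morphisms from them to $Y$ whose images exhaust $Y(\C)$. A scheme covered by
dense schemes is dense, and so is a product of two dense schemes. Affine spaces
are dense. By Assumption \ref{ass}(a), so is $\GL_1$, and hence so is $\GL_r$,
by its big cell.

\subsection{Reminder on Stokes cocycles}
The Stokes groups are in general not of the form $N_\bI$, so we pass to a
redundant presentation. Fix $p\in D$. Write $i\prec_\theta i'$ if
$\exp(q_i-q_{i'})$ decays rapidly on a sector around $\arg z=\theta$. This is a
total order unless $\theta$ is a \emph{Stokes direction}.

Choose $0<\theta_1<\dots<\theta_k<2\pi$, with $k\geq3$, and put
$\theta_{j+k}=\theta_j+2\pi$. We require that no $\theta_j$ be a Stokes
direction, that each $[\theta_j,\theta_{j+1}]$ contain at most one, and that
there be indices $j(1)<\dots<j(s)$ with $d_\nu\leq\theta_{j(\nu)}$ and no Stokes
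direction in $(d_\nu,\theta_{j(\nu)}]$. Set
\[
N_j=1+\bigoplus_{i\prec_{\theta_j}i'}\Hom(V_{i'},V_i),\qquad
G_j=N_j\cap N_{j+1}.
\]
Each $N_j$ is of the form $N_\bI$, and $hN_{j+k}h^{-1}=N_j$ for
$h\in H^\sigma$. Let $F_j\subset N_j$ be $\Sto_{d_\nu}$ if $j=j(\nu)$, and the
trivial group otherwise. Consider
\begin{align*}
\Psi:H^\sigma\times\prod_{j=1}^kG_j\times\prod_{j=1}^kF_j
&\longrightarrow H^\sigma\times\prod_{j=1}^kN_j,\\
(h,(\phi_j),(f_j))&\longmapsto(h,(U_j)),\qquad U_j=\phi_jf_j\phi_{j-1}^{-1},
\end{align*}
where $\phi_0=h\phi_kh^{-1}$. Then
\begin{equation}\label{eq:gauge}
hU_k\cdots U_1=\phi_0\,(hf_k\cdots f_1)\,\phi_0^{-1}.
\end{equation}

\begin{lemma}\label{lem:cocycle}
The morphism $\Psi$ is an isomorphism over $\Z$.
\end{lemma}

\begin{proof}
For fixed $h$, let $\Lambda$ be the sheaf, on the circle of directions, of the
automorphisms of the formal model that are asymptotic to the identity. For the
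covering by the arcs $[\theta_j,\theta_{j+1}]$, its $0$-cochains form
$\prod G_j$ and its $1$-cocycles form $\prod N_j$. A theorem of Loday-Richaud
\cite{LR} (see also \cite{Bo21}) states that the natural map
$\prod_\nu\Sto_{d_\nu}\to H^1(S^1,\Lambda)$ is bijective. Moreover, the
$0$-cochains act freely on the $1$-cocycles, because an automorphism of a
meromorphic connection which is formally the identity is the identity. Hence
$\Psi$ is bijective on complex points. Both sides being smooth and connected, it
is an isomorphism over $\C$.

Regard $\Psi$ as a polynomial map between affine spaces over the coordinate ring
$\Z[H^\sigma]$, fixing the origin. Its linear part is a direct sum over the
maximal intervals on which a relation $i\prec_\theta i'$ holds, taken modulo
continuation by $2\pi$. Such an interval contains $l\geq1$ of the $\theta_j$,
$l-1$ of the arcs, and exactly one direction which is singular for $(i,i')$.
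After transport by powers of $h$, the corresponding summand is
\[
(x_1,\dots,x_{l-1},y)\longmapsto
(x_j-x_{j-1}+\delta_{j,j_0}\,y)_{1\leq j\leq l},\qquad x_0=x_l=0,
\]
for some $j_0$. This map is invertible over $\Z$. The formal inverse of $\Psi$
therefore has coefficients in $\Z[H^\sigma]$. It coincides with the polynomial
inverse over $\C$, which proves the lemma.
\end{proof}

\subsection{The system attached to a wild character variety}

\begin{proof}[Proof that Theorem \ref{thm:systems} implies Theorem \ref{thm:main}]
Recall that the closure of a conjugacy class in $\GL_r(\C)$ consists of the
conjugates of the block upper triangular matrices with certain fixed scalar
diagonal blocks. For each eigenvalue, the sizes of these blocks form the
partition dual to its Jordan type (see \cite{KP}).

Choose an element $i_\omega$ in each orbit $\omega$. Let
$H^\sigma_0\subset H^\sigma$ consist of the $h$ whose block
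$V_i\to V_{\sigma(i)}$ has the triangular form attached to $\cC_\omega$ if
$i=i_\omega$, and is the identity for the other $i$. The formal monodromies of
$h\in H^\sigma(\C)$ lie in the closures of the $\cC_\omega$ if and only if $h$ is
$H$-conjugate to an element of $H^\sigma_0(\C)$.

The map $(h,U_k)\mapsto hU_k$ identifies $H^\sigma_0\times N_k$ with the scheme
of values of a letter with constant labels. Its column partition is given by the
$V_i$, ordered by $\prec_{\theta_k}$, each $V_{i_\omega}$ being subdivided
according to the triangular form. Therefore
\[
\prod_{j=1}^g[A_j,B_j]\ \prod_{p\in D}
C_p^{-1}\,(h_pU_{p,k_p})\,U_{p,k_p-1}\cdots U_{p,1}\,C_p=1
\]
is a quadratic system $\cS$ in the variables $A_j,B_j,C_p$.

Apply $\Psi^{-1}$ at each $p$, and replace $C_p$ by $\phi_{p,0}^{-1}C_p$. By
Lemma \ref{lem:cocycle} and \eqref{eq:gauge}, this defines an $R$-morphism
$\Sol(\cS)\to\Rep$. Its image consists of all the points with
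$h_p\in H^\sigma_{p,0}$ for every $p$. Composing with the action of $\prod H_p$,
we get an $R$-morphism from the dense scheme $\prod H_p\times\Sol(\cS)$, with
image $\Rep(\overline\cC)$. This proves the assertion for
$\Rep(\overline\cC)$, and hence for its open subset $\Rep(\cC)$.
\end{proof}

\section{Splitting a word along a subspace}\label{sec:split}

\subsection{Corners}
The \emph{corner} between two consecutive letters of a word is the pair
$(\bJ,\bI)$ formed by the column partition of the first and the row partition of
the second. It is
\begin{itemize}
\item \emph{nested} if one of the two partitions is obtained from the other by
merging consecutive parts;
\item a \emph{crossing} if $\bJ=(\dots,A,B,\dots)$ and $\bI=(\dots,B,A,\dots)$
differ by the exchange of two consecutive parts.
\end{itemize}
Corners of these two kinds are called \emph{elementary}. A corner adjacent to a
non-proper letter is nested.

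\begin{lemma}\label{lem:absorb}
Let $M$ be a letter with constant labels and row partition $\bM$, and let $m$ be
its value whose arbitrary blocks vanish. Assume that each root subgroup of
$N_\bM$ lies in $N_\bJ$ or in $mN_\bI m^{-1}$. Then each value of $M$ can be
written $umu'$, where $u\in N_\bJ$ and $u'\in N_\bI$ are given by $R$-morphisms
and are equal to $1$ for the value $m$.
\end{lemma}

\begin{proof}
The values form the coset $N_\bM m$. Multiplication of the root subgroups, in
any order, is an isomorphism of $\Z$-schemes onto $N_\bM$. Put first those which
lie in $N_\bJ$.
\end{proof}

At a corner $(\bJ,\bI)$, the factors $u$ and $u'$ are absorbed by the two
adjacent letters. Hence a system of equations having the fixed matrix $m$ at
this corner is covered by the system having the letter $M$ there. For $m=1$ we
speak of \emph{inserting} $[\bM]$.

\begin{lemma}\label{lem:elementary}
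A corner between two proper letters can be replaced with a chain of elementary
corners by inserting proper letters.
\end{lemma}

\begin{proof}
Order the nonempty sets $J_a\cap I_b$ lexicographically by $(a,b)$ to get
$\bM_0$, and by $(b,a)$ to get $\bM_r$. The corners $(\bJ,\bM_0)$ and
$(\bM_r,\bI)$ are nested. Go from $\bM_0$ to $\bM_r$ by a shortest sequence
$\bM_0,\bM_1,\dots,\bM_r$ of exchanges of consecutive parts. Every root subgroup
of $N_{\bM_0}$ lies in $N_\bJ$ or in $N_\bI$, so $[\bM_0]$ can be inserted. A
pair of parts is exchanged only if its indices $b$ are in decreasing order.
Thus every root subgroup of $N_{\bM_{j+1}}$ lies in $N_{\bM_j}$ or in $N_\bI$,
and $[\bM_1],\dots,[\bM_r]$ can be inserted one after another.
\end{proof}

\subsection{Subspaces at an elementary corner}
A \emph{type} at a crossing of rank $n$ is a triple $(Q,A',B')$ with
\[
Q\subset\{1,\dots,n\},\quad
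A'=\{a_1<\dots<a_e\}\subset A\smallsetminus Q,\quad
B'=\{b_1<\dots<b_e\}\subset B\smallsetminus Q.
\]
At a nested corner, a type is a subset $Q$, and we put $A'=B'=\emptyset$. With
$E_{ab}$ denoting the matrix units, we attach to a type
\[
\begin{aligned}
S^-&=Q\cup B', & c^-&=1+\textstyle\sum_jE_{a_jb_j}\in N_\bJ,\\
S^+&=Q\cup A', & c^+&=1+\textstyle\sum_jE_{b_ja_j}\in N_\bI,
\end{aligned}
\]
and the \emph{standard subspace}
\[
c^-\C^{S^-}=c^+\C^{S^+}=\C^Q\oplus\bigoplus_j\C\,(e_{a_j}+e_{b_j}).
\]

\begin{lemma}\label{lem:normal}
At an elementary corner, every subspace $K\subset\C^n$ is the image of a
standard subspace by some $\gamma\in(P_\bJ\cap P_\bI)(\C)$.
\end{lemma}

\begin{proof}
Let $\bM$ be the finer of the two partitions in the nested case, and the
partition obtained by merging $A$ and $B$ in the case of a crossing. In both
cases $N_\bM\subset P_\bJ\cap P_\bI$. Let $K_a$ be the projection to $\C^{M_a}$
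of $K\cap\C^{M_1\cup\dots\cup M_a}$. Linear sections of these projections extend
to an element of $N_\bM$ mapping $\bigoplus K_a$ onto $K$. So we may assume that
$K=\bigoplus K_a$.

A change of basis in $\C^{M_a}$ makes $K_a$ a coordinate subspace, and it is
allowed unless $M_a=A\cup B$. In that case, complete bases of $K_a\cap\C^A$ and
$K_a\cap\C^B$ to a basis of $K_a$ with vectors $u_j+v_j$, where $u_j\in\C^A$ and
$v_j\in\C^B$. The $u_j$ are independent modulo $K_a\cap\C^A$, and the $v_j$ are
independent modulo $K_a\cap\C^B$. Separate changes of basis in $\C^A$ and $\C^B$
therefore give the standard form.
\end{proof}

The matrix $m=(c^-)^{-1}c^+$ acts by
\[
e_{a_j}\longmapsto e_{b_j},\qquad e_{b_j}\longmapsto e_{b_j}-e_{a_j},
\]
and fixes the other basis vectors. It maps $\C^{S^+}$ onto $\C^{S^-}$. Let $m'$
be the induced map between these subspaces, and $m''$ the induced map between
the quotients. At a nested corner both are the identity. At a crossing they are
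the values, with vanishing arbitrary blocks, of the following letters $M'$ and
$M''$.
\begin{itemize}
\item The row partition of $M'$ is $\bJ\cap S^-$, with the part $B\cap S^-$
subdivided as $(B\cap Q,\,B')$. Its column partition is the same with $A'$ in
place of $B'$. All labels are $1$.
\item The row partition of $M''$ is $\bJ\smallsetminus S^-$, with the part
$A\smallsetminus Q$ subdivided as $(A',\,A\smallsetminus(Q\cup A'))$. Its column
partition is the same with $B'$ in place of $A'$. The label of the block
$(A',B')$ is $-1$, and the others are $1$.
\end{itemize}

\begin{lemma}\label{lem:middle}
The letter $M'$ satisfies the hypothesis of Lemma \ref{lem:absorb} for
$(\bJ\cap S^-,\,\bI\cap S^+)$, and $M''$ satisfies it for
$(\bJ\smallsetminus S^-,\,\bI\smallsetminus S^+)$.
\end{lemma}

\begin{proof}
For $M'$, the only roots that do not belong to $\bJ\cap S^-$ are the $(x,b_j)$
with $x\in B\cap Q$. Conjugation by $m'$ matches them with the roots $(x,a_j)$.
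For $M''$, the only extra roots are the $(a_j,x)$ with
$x\in A\smallsetminus(Q\cup A')$, and they are matched with the roots $(b_j,x)$.
In both cases we get roots of $\bI$, since $B$ precedes $A$ in $\bI$.
\end{proof}

\subsection{The split systems}\label{ss:split}
Let $W=X_1\cdots X_k$ be a word of rank $n$ in a quadratic system $\cS$, and
assume that $X_k$ is proper. By Lemma \ref{lem:elementary}, we may assume that
the corner between $X_i$ and $X_{i+1}$ is elementary for $1\leq i<k$. We call it
the $i$-th corner. Denote by $\bI^i$, $\bJ^i$ and $L_{i,a}$ the row partition,
the column partition and the labels of $X_i$.

Let $S$ be the first part of $\bJ^k$ and $S^c$ its complement, so that
$0<|S|<n$. We can insert $[(S,S^c)]$ after $X_k$. It is therefore enough to
cover the scheme $\Sol^*(\cS)$ obtained by replacing the equation of $W$ with
\begin{equation}\label{eq:relaxed}
X_1\cdots X_k\in N_{(S,S^c)}.
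\end{equation}
This condition says that the product preserves $\C^S$, and induces the identity
on $\C^S$ and on $\C^n/\C^S$. Nothing is required of its remaining block.

A \emph{pattern} $\tau$ is a choice of a type at each of the corners
$1,\dots,k-1$, such that
\begin{equation}\label{eq:pattern}
|I^i_a\cap S^+_{i-1}|=|J^i_a\cap S^-_i|\qquad\text{for all }i,a.
\end{equation}
Here the index $i$ refers to the objects attached to the $i$-th type, and we put
$S^+_0=S^-_k=S$. For a pattern, we introduce new variables
\[
y_{i,a},\qquad z_{i,a},\qquad \delta_{i,a,b}\quad(i<k),
\]
of sizes $|J^i_a\cap S^-_i|$, $|J^i_a\smallsetminus S^-_i|$ and
$|J^i_a\cap I^{i+1}_b|$. Those of size zero are omitted. We also introduce the
following letters.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
&\text{row partition}&\text{column partition}&\text{labels}\\ \hline
X'_i&\bI^i\cap S^+_{i-1}&\bJ^i\cap S^-_i&(y_{i,a})_a\\
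X''_i&\bI^i\smallsetminus S^+_{i-1}&\bJ^i\smallsetminus S^-_i&(z_{i,a})_a\\
Y_{i,a}&(I^i_a\cap S^+_{i-1},\,I^i_a\smallsetminus S^+_{i-1})
&(J^i_a\cap S^-_i,\,J^i_a\smallsetminus S^-_i)&(y_{i,a},z_{i,a})\\
G^-_{i,a}&\bI^{i+1}\cap J^i_a&\bI^{i+1}\cap J^i_a&(\delta_{i,a,b})_b\\
G^+_{i,b}&\bJ^i\cap I^{i+1}_b&\bJ^i\cap I^{i+1}_b&(\delta_{i,a,b})_a
\end{array}
\]

\begin{definition}
The \emph{split system} $\cS_\tau$ is obtained from $\cS$ by replacing $W$ with
the two words
\begin{equation}\label{eq:two}
X'_1M'_1X'_2\cdots M'_{k-1}X'_k,\qquad
X''_1M''_1X''_2\cdots M''_{k-1}X''_k,
\end{equation}
of ranks $|S|$ and $n-|S|$, and with one \emph{band} for each pair $(i,a)$. The
band is the word of rank $|I^i_a|$ given by
\begin{equation}\label{eq:band}
Y_{i,a}^{-1}\ (G^+_{i-1,a})^{-1}\ L_{i,a}\ G^-_{i,a}.
\end{equation}
Here $L_{i,a}$ is regarded as a letter with one part. We omit $G^+_{0,a}$ and
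$G^-_{k,a}$, as well as $M'_i$ and $M''_i$ at nested corners.
\end{definition}

The system $\cS_\tau$ is quadratic. Indeed, each label of $W$ has moved to one
band. The variables $y$ and $z$ occur once in \eqref{eq:two} and once, inverted,
in a band. The variable $\delta_{i,a,b}$ occurs in the band $(i,a)$ and,
inverted, in the band $(i+1,b)$.

\begin{proposition}\label{prop:split}
The scheme $\Sol(\cS)$ is covered by the products of the $\Sol(\cS_\tau)$ with
affine spaces, where $\tau$ runs over the patterns.
\end{proposition}

\begin{proof}
\emph{Construction of the morphisms.} Start from a solution of $\cS_\tau$ in an
$R$-algebra. By Lemmas \ref{lem:absorb} and \ref{lem:middle}, we first replace
the values of $M'_i,M''_i$ with $m'_i,m''_i$. This changes only the arbitrary
blocks of the $X'_j$ and $X''_j$.

An element $\gamma_i\in P_{\bJ^i}\cap P_{\bI^{i+1}}$ is a matrix of blocks
indexed by the sets $J^i_a\cap I^{i+1}_b$. The block in position
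$((a,b),(a',b'))$ vanishes unless $a\leq a'$ and $b\leq b'$. For $1\leq i<k$, we
define $\gamma_i$ by taking the blocks with $a=a'$ from $G^-_{i,a}$ and those
with $b=b'$ from $G^+_{i,b}$. The two prescriptions overlap only in the diagonal
blocks, where both give $\delta_{i,a,b}$. The blocks with $a<a'$ and $b<b'$ are
free parameters. We put $\gamma_0=\gamma_k=c^+_0=c^-_k=1$.

Next we define, with rows split by $S^+_{i-1}$ and columns split by $S^-_i$,
\[
\widetilde X_i=\begin{pmatrix}X'_i&Z_i\\0&X''_i\end{pmatrix}.
\]
An entry of $Z_i$ in $I^i_a\times J^i_b$ is zero if $a>b$, is taken from
$Y_{i,a}$ if $a=b$, and is a free parameter if $a<b$. Then $\widetilde X_i$ is
block triangular for $(\bI^i,\bJ^i)$, with diagonal blocks $Y_{i,a}$. Set
\begin{equation}\label{eq:X}
X_i=\gamma_{i-1}c^+_{i-1}\,\widetilde X_i\,(\gamma_ic^-_i)^{-1}.
\end{equation}
Since $c^+_{i-1}\in N_{\bI^i}$ and $c^-_i\in N_{\bJ^i}$, this matrix is block
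triangular too, with diagonal blocks
$G^+_{i-1,a}Y_{i,a}(G^-_{i,a})^{-1}$. By \eqref{eq:band} these are the labels
$L_{i,a}$. Thus \eqref{eq:X} is a value of the $i$-th letter of $W$. Finally,
\begin{equation}\label{eq:product}
X_1\cdots X_k=\widetilde X_1m_1\widetilde X_2\cdots m_{k-1}\widetilde X_k.
\end{equation}
The right-hand side lies in $P_{(S,S^c)}$, and its two diagonal blocks are the
products \eqref{eq:two}. So \eqref{eq:relaxed} holds. We have defined an
$R$-morphism $\Sol(\cS_\tau)\times\mathbb A^N\to\Sol^*(\cS)$, where
$\mathbb A^N$ is the space of free parameters.

\emph{Surjectivity.} Take a complex point of $\Sol^*(\cS)$, and put
$K_i=X_{i+1}\cdots X_k\,\C^S$. Then $K_0=K_k=\C^S$. At each corner, Lemma
\ref{lem:normal} provides a type and an element $\gamma_i$ with
\[
K_i=\gamma_ic^-_i\,\C^{S^-_i}=\gamma_ic^+_i\,\C^{S^+_i}.
\]
Define $\widetilde X_i$ by \eqref{eq:X}. It maps the coordinate flag of $\bJ^i$
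onto that of $\bI^i$, and it maps $\C^{S^-_i}$ onto $\C^{S^+_{i-1}}$. Comparing
the dimensions of intersections gives \eqref{eq:pattern}, so the types form a
pattern $\tau$.

Read the values of $X'_i,X''_i,Y_{i,a}$ from $\widetilde X_i$, and those of
$G^-_{i,a},G^+_{i,b}$ from $\gamma_i$. Give $M'_i,M''_i$ the values
$m'_i,m''_i$. The equations \eqref{eq:band} hold by \eqref{eq:X}. The equations
\eqref{eq:two} hold by \eqref{eq:relaxed} and \eqref{eq:product}. We obtain a
solution of $\cS_\tau$, which maps to the given point for suitable values of the
free parameters.
\end{proof}

\section{The case of open components}\label{sec:open}

We prove Theorem \ref{thm:systems} by induction on $n$, starting from the empty
system. Assumption \ref{ass} for $n$ implies the same assumption for smaller
ranks. From now on we assume the theorem for all systems whose words have rank
less than $n$.

\subsection{The graph of a system}
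Let $\Gamma(\cS)$ be the graph whose vertices are the words of rank $n$ and
whose edges are the variables of size $n$. An edge joins the two words, possibly
equal, in which the variable occurs. Such a variable can only label non-proper
letters. A connected component is \emph{open} if one of its words contains a
proper letter, and \emph{closed} otherwise.

Suppose that an edge $\xi$ joins two distinct words $(\lambda\xi)U_1$ and
$(\mu\xi^{-1})U_2$. Eliminating $\xi=\mu U_2$ replaces them with the single word
$(\lambda\mu)U_2U_1$, and does not change the scheme of solutions. By
contracting a spanning tree in this way, a component with first Betti number $b$
becomes a single word containing $b$ variables of size $n$, each of them twice.
Open components remain open, and closed ones remain closed.

\subsection{Reduction of the Betti numbers}

\begin{proposition}\label{prop:open}
If all the components of $\Gamma(\cS)$ are open, then $\Sol(\cS)$ is dense.
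\end{proposition}

\begin{proof}
If the graph is empty, this is the induction hypothesis. Otherwise we use a
second induction, first on the largest Betti number $b$ of a component, and then
on the number of components attaining it. It suffices to replace one such
component with finitely many open components of smaller Betti number, possibly
none.

Contract the component to a word $W$. Move the scalar factors of its non-proper
letters into the labels of a proper letter, and delete the resulting identity
letters. Then $W$ has exactly $2b$ non-proper letters, of the form $\xi^{\pm1}$.
A \emph{run} is a maximal cyclic sequence of consecutive non-proper letters.

\subsubsection*{Case 1: there is no run}
All the letters of $W$ are proper, so the words \eqref{eq:two} and
\eqref{eq:band} have rank less than $n$. Proposition \ref{prop:split} removes
the component.

\subsubsection*{Case 2: there are at least two runs}
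Apply Proposition \ref{prop:split}. The preliminary insertions of Lemma
\ref{lem:elementary} take place between proper letters, so they do not affect
the runs. In $\cS_\tau$, the new words of rank $n$ are the bands of the $2b$
non-proper letters. Each of them contains a proper letter $Y_{i,1}^{-1}$, since
$0<|S|<n$. Hence the new components are open.

Their edges are the $b$ old variables, together with one variable $\delta$ for
each corner inside a run. The latter edges form one path for each run.
Contracting these paths leaves a graph with $b$ edges, at least two vertices and
no isolated vertex. A component of this graph either has at least two vertices
or misses an edge. In both cases its Betti number is less than $b$.

\subsubsection*{Case 3: there is exactly one run}
After replacing a variable with its inverse if necessary, we may assume that the
run ends with $\xi$.

Suppose first that it begins with $\xi^{-1}$. Then $W=U\xi^{-1}W_0\xi$, where
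$U$ consists of proper letters and the variables of $W_0$ occur nowhere else.
Conjugating these variables by $\xi$ replaces $W$ with $UW_0$ and splits off a
factor $\GL_n$ from $\Sol(\cS)$. The Betti number drops by one.

Suppose now that the run does not begin with $\xi^{-1}$. Let $X$ be the proper
letter following $\xi$, and $\bI$ its row partition. Form a new word by placing
$[\bI]$ immediately before $\xi^{-1}$. Given a solution of the new system in
which this letter has the value $u$, the substitution
\[
\xi\longmapsto\xi u^{-1},\qquad X\longmapsto uX
\]
gives a solution of the old one. Every solution is obtained in this way, with
$u=1$. The new word has two runs and the same $b$, so Case 2 applies.
\end{proof}

\section{The case of a closed component}\label{sec:closed}

A closed component contracts to an equation $w(\xi_1,\dots,\xi_b)=\lambda$,
where $\lambda\in R^\times$ and each variable occurs in $w$ once with each
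exponent. These variables occur in no other word. By the classification of
orientable quadratic words \cite[Ch.~I, \S7]{LyS}, an automorphism of the free
group carries $w$ to a product of $r\leq b/2$ commutators of distinct
generators. The component therefore contributes to $\Sol(\cS)$ a direct factor
$\GL_n^{b-2r}\times\Com_r(\lambda)$, where
\[
\Com_r(\lambda)=\Bigl\{(A_j,B_j)\in\GL_n^{2r}\Bigm|
\prod_{j=1}^r[A_j,B_j]=\lambda\Bigr\}.
\]

\begin{proposition}\label{prop:closed}
The scheme $\Com_r(\lambda)$ is dense.
\end{proposition}

This is clear if $r=0$ or $n=1$, and there is no complex point unless
$\lambda^n=1$. We assume below that $r\geq1$, $n\geq2$ and $\lambda^n=1$.

\subsection{The case $r=1$}
Let $\lambda=1$. Simultaneously diagonalizable pairs are Zariski dense among the
commuting pairs \cite{MT}. They form the image of the dense scheme
$\GL_n\times T\times T$, where $T$ is the diagonal torus. This settles the case
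$\lambda=1$ in every rank.

Let $\lambda$ have order $d$, and let $ABA^{-1}=\lambda B$. Then $A$ maps the
generalized eigenspace of $B$ for $\beta$ onto that for $\lambda^{-1}\beta$.
Choose one eigenvalue in each orbit of $\langle\lambda\rangle$, and let $V_0$ be
the sum of the corresponding generalized eigenspaces. We have
$\C^n=\bigoplus_{i=0}^{d-1}A^iV_0$, and the automorphisms $A_0=A^d|_{V_0}$ and
$B_0=B|_{V_0}$ commute. In a suitable basis, $B$ is block diagonal with blocks
$\lambda^{-i}B_0$, and $A$ is block cyclic with blocks $1,\dots,1,A_0$.
Conversely, these formulas give a point of $\Com_1(\lambda)$ for every commuting
pair $(A_0,B_0)$. Thus $\Com_1(\lambda)$ is covered by the product of $\GL_n$
with the scheme of commuting pairs in $\GL_{n/d}$, and it is dense.

\subsection{The case $r\geq2$}
We first recall a standard consequence of point counting.

\begin{lemma}\label{lem:irreducible}
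The variety $\Com_r(\lambda)(\C)$ is irreducible.
\end{lemma}

\begin{proof}
Consider $\Com_r(\lambda)$ over $\Z[\lambda]$. It is a fibre of a morphism
$\GL_n^{2r}\to\SL_n$. So in every characteristic, each geometric component has
dimension at least $e=(2r-1)n^2+1$. By the formula of Frobenius, with
$G=\GL_n(\mathbb F_q)$, the number of $\mathbb F_q$-points is
\[
|G|^{2r-1}\sum_\chi\frac{\chi(\lambda^{-1})}{\chi(1)^{2r-1}},
\]
where $\chi$ runs over the irreducible characters of $G$. The characters of
$G/\SL_n(\mathbb F_q)$ contribute $q-1$ to the sum. Each irreducible character
$\psi$ of $\SL_n(\mathbb F_q)$ lies under at most $q-1$ characters $\chi$, and
these have degree at least $\psi(1)$. The other terms therefore contribute at
most $(q-1)\sum_{\psi\neq1}\psi(1)^{-2}$ in absolute value. By
\cite[Th.~1.1]{LS}, $\sum_{\psi\neq1}\psi(1)^{-2}$ tends to $0$ as
$q\to\infty$, for fixed $n$.

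The number of points is thus $(1+o(1))q^e$. By the Lang--Weil estimates, all the
closed fibres over $\Z[\lambda]$ are geometrically irreducible. Hence so is the
generic fibre.
\end{proof}

Let $Z$ be the Zariski closure of the set of $R$-points in
$\Com_r(\lambda)(\C)$. Let $t=\operatorname{diag}(t_1,\dots,t_n)$ be given by
Assumption \ref{ass}(b).

\begin{lemma}\label{lem:slice}
The set $Z$ contains every point for which $A_1$ is conjugate to $t$.
\end{lemma}

\begin{proof}
Let $X$ and $X'$ be the upper triangular letters with diagonals $t$ and
$t^{-1}$. The equation
\[
\xi X\xi^{-1}\ \eta X'\eta^{-1}\ \prod_{j=2}^r[A_j,B_j]=\lambda
\]
is a quadratic system whose only component is open. Its scheme of solutions is
dense by Proposition \ref{prop:open}. We can write $X=utu^{-1}$ and
$X'=u't^{-1}u'^{-1}$, with $u,u'$ upper unitriangular and polynomial over $R$ in
$X,X'$. Indeed, their entries are found one superdiagonal after another, by
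dividing by the units $t_i-t_j$ and $t_i^{-1}-t_j^{-1}$. Put
\[
A_1=\xi X\xi^{-1},\qquad B_1=\eta u'u^{-1}\xi^{-1}.
\]
Then $B_1A_1^{-1}B_1^{-1}=\eta X'\eta^{-1}$, so we get an $R$-morphism to
$\Com_r(\lambda)$. A point with $A_1=\xi t\xi^{-1}$ is reached by taking $X=t$,
$X'=t^{-1}$ and $\eta=B_1\xi$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:closed}]
If $s$ commutes with $B_1$, then $[A_1s,B_1]=[A_1,B_1]$. For a point $x$, we
write $x\cdot s$ for the point obtained by replacing $A_1$ with $A_1s$. The Dehn
twist $x\mapsto x\cdot B_1$ is an automorphism defined over $R$, so it preserves
$Z$. Assume that the $n$ eigenvalues of $B_1$ are multiplicatively independent.
Then the powers of $B_1$ are Zariski dense in its centralizer. Consequently, if
$x\in Z$, then $x\cdot s\in Z$ for all $s$ in this centralizer.

Let $\cC_t$ be the conjugacy class of $t$. The multiplication
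$\cC_t\times T\to\GL_n$ is a submersion at $(t,1)$, because the tangent space to
$\cC_t$ at $t$ consists of all the matrices with zero diagonal. So it is
dominant. Since a general $B_1$ is diagonalizable, there is a dense open subset
$\Omega\subset\GL_n^2$ with the following property: for $(A_1,B_1)\in\Omega$,
some $s$ commuting with $B_1$ satisfies $A_1s^{-1}\in\cC_t$.

By Lemma \ref{lem:slice}, $Z$ therefore contains every point such that
$(A_1,B_1)\in\Omega$ and $B_1$ has multiplicatively independent eigenvalues. The
projection to $(A_1,B_1)$ is surjective, since $r\geq2$ and every element of
$\SL_n(\C)$ is a commutator. So we have only excluded countably many proper
closed subsets of $\Com_r(\lambda)(\C)$. By Lemma \ref{lem:irreducible}, the
remaining points are Zariski dense, and $Z$ is the whole variety.
\end{proof}

\subsection{Conclusion}
For an arbitrary system $\cS$ with words of rank at most $n$, the scheme
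$\Sol(\cS)$ is the product of the factors coming from the closed components and
of the scheme of solutions of the remaining words. The former are dense by
Proposition \ref{prop:closed}, and the latter by Proposition \ref{prop:open}.
This completes the induction, and proves Theorems \ref{thm:systems} and
\ref{thm:main}.\qed

Theorem \ref{thm:systems} also applies to the multiplicative quiver varieties of
\cite{CBS}, for an arbitrary quiver, possibly with loops. Fix a dimension vector
$(\alpha_v)$ and parameters $\lambda_v$. For each arrow $a$, let $a^*$ be the
opposite arrow, with $a^{**}=a$, and put $\epsilon(a)=1$ and $\epsilon(a^*)=-1$.
Order the arrows of the doubled quiver. Consider the scheme of its
representations $(x_a)$ of dimension $(\alpha_v)$ such that all the
$1+x_ax_{a^*}$ are invertible and
\[
\prod_{a\text{ with head }v}(1+x_ax_{a^*})^{\epsilon(a)}=\lambda_v
\qquad\text{for each vertex }v.
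\]

\begin{corollary}
If $\lambda_v\in R^\times$ and $2\alpha_v\leq n$ for all $v$, this scheme is
dense.
\end{corollary}

\begin{proof}
For each arrow $a$ of the original quiver, consider the equation
\[
\begin{pmatrix}1&x_a\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\x_{a^*}&1\end{pmatrix}
\begin{pmatrix}\xi_a^{-1}&*\\0&\xi_{a^*}\end{pmatrix}
\begin{pmatrix}1&0\\ *&1\end{pmatrix}=1.
\]
By block Gaussian elimination, it is solvable exactly when
$\xi_a=1+x_ax_{a^*}$ and $\xi_{a^*}=1+x_{a^*}x_a$, and the two starred blocks
are then unique. Together with the equations
$\lambda_v^{-1}\prod\xi_a^{\epsilon(a)}=1$ at the vertices, these equations form
a quadratic system whose scheme of solutions is the one considered.
\end{proof}

\end{document}
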